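\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\theoremstyle{remark}
\newtheorem{question}[subsection]{Question}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[Toric towers]{Toric towers and the birational classification of
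large group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a finite group act effectively on a rationally connected variety of
dimension $n$, and suppose that it contains $(\ZZ/m)^n$ with $m$ large
compared to $n$. We show that the action is birational to a tower of
torus fibrations, and that any two such towers are connected by
splitting and merging their steps. Consequently the normalizer of
$(\ZZ/m)^n$ in the Cremona group of rank $n$ is generated by monomial
maps and mutations, and birational toric actions have isogenous
lattices. For coprime semidirect products $A\rtimes\ZZ/p$ this leads to
a complete birational classification of linear and toric actions by ray
class groups.
\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

\subsection{}
Let $G$ be a finite group acting on a smooth complex variety of
dimension $n$. The stabilizers can be made abelian by equivariant
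blowups \cite{Batyrev,RY1}, and Borisov and Gunnells \cite{BG} showed
that the maximal wonderful blowup of the stabilizer stratification does
this canonically. One would like to use such models to decide when two
actions are equivariantly birational, and first of all to decide it for
linear actions.

For an abelian group $A$, Reichstein and Youssin \cite{RY2} gave the
full answer. Two faithful $n$-dimensional representations are birational
if and only if the exterior products of their weights agree up to sign
in $\bigwedge^n\widehat A$. The condition is empty unless $A$ has rank
$n$, and in that case the classes are indexed by $(\ZZ/m)^*/\pm1$, where
$m$ is the smallest invariant factor of $A$.

Much less is known for nonabelian groups. The stabilizer data of an
abelianized model define the Burnside class of Kresch and Tschinkel
\cite{KT1}, which for linear actions is computed on a wonderful blowup
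\cite{KT2}. It distinguishes many actions \cite{TYZ}, but it gives only
a necessary condition. To classify actions one needs control of the
birational maps themselves. This is available for surfaces \cite{DI},
and in higher dimension mainly when a rigidity theorem rules out
invariant fibrations. A linear action on a vector space of dimension at
least two always has such a fibration.

\subsection{}
We describe all equivariant birational maps, in every dimension, when
$G$ has a normal abelian subgroup $A$ that is \emph{large} (Definition
\ref{large}). This holds if $A$ contains $(\ZZ/m)^n$ with $m$ greater
than a constant $c_n$. By the Jordan property \cite{PS,Birkar}, it holds
for some $A\subseteq G$ as soon as $G$ contains $(\ZZ/m)^n$ with $m$
sufficiently large in terms of $n$.

The main result (Theorem \ref{main}) is a Jordan--H\"older theorem. A
rationally connected $G$-variety of dimension $n$ is birational to an
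equivariant tower of torus fibrations, and any two towers are connected
by splitting and merging steps. We draw three consequences.

The first (Theorem \ref{noether}) is an analogue of the
Noether--Castelnuovo theorem in all dimensions. For $m>c_n$ the
normalizer of the diagonal group $(\ZZ/m)^n$ in the Cremona group is
generated by ${\rm GL}_n(\ZZ)$ and the maps
$x_n\mapsto x_nf(x_1^m,\dots,x_{n-1}^m)$. This resembles Blanc's theorem
on symplectic maps of the plane \cite{Blanc}. By contrast, for $n\geq3$
the whole Cremona group is not generated by linear and de Jonqui\`eres
maps \cite{BLZ}.

The second (Theorem \ref{isogeny}) is a nonabelian form of the
Reichstein--Youssin invariant. If two toric actions of $G$ are
birational, then their character lattices, together with their maps to
$\widehat A$, become isomorphic after inverting $|G/A|$.

The third (Theorem \ref{classification}) is a complete classification of
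the toric actions, and in particular of the linear ones, for
$G=A\rtimes\ZZ/p$ with $p$ a prime not dividing $|A|$. The group
$(\ZZ/m)^*/\pm1$ above is a ray class group of $\QQ$. It is now joined
by a ray class group of $\QQ(\zeta_p)$, most of which cannot be seen by
restricting to abelian subgroups (Example \ref{wreath}).

The constant $c_n$ comes from the boundedness of Fano varieties and is
not explicit. We make no claim about groups that are not large.

\subsection{}
The closest earlier work is that of Cheltsov, Dubouloz and Kishimoto
\cite{CDK}. They combined the Sarkisov program with Birkar's theorem to
study large groups acting on toric varieties with irreducible lattice.
In that case there are no fibrations, and Corollary \ref{irreducible} is
essentially theirs. The principle that a large abelian group of full
rank forces toric geometry is due to Xu \cite{Xu} and Moraga
\cite{Moraga}, and the existence of a tower is a form of it. What is new
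here is the comparison of different towers, and its consequences. The
comparison uses a plane of adjoint divisors, as in the proof of the
Sarkisov program by Hacon and McKernan \cite{HM}. Our use of monomial
valuations in Section \ref{lattices} is modelled on the tropicalization
of cluster transformations \cite{GHK}.

\subsection{Notations}
Varieties are defined over $\CC$ unless another field is named.
Throughout, $G$ is a finite group, $A$ is a normal abelian subgroup, and
$\widehat A=\Hom(A,\CC^*)$. A \emph{canonical Fano variety} is a
geometrically integral normal projective variety $X$ with canonical
singularities and $-K_X$ ample.

For a finite abelian group $B$, let $\mu_r(B)$ be the least index of a
subgroup generated by $r$ elements. Thus $\mu_r(B)=1$ if $B$ lies in an
$r$-dimensional torus, and $\mu_{n-1}(B)\geq m$ if $B$ contains
$(\ZZ/m)^n$. For any subgroup $B'\subseteq B$, lifting generators gives
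\begin{equation}\label{subadd}
\mu_{r+s}(B)\leq\mu_r(B')\,\mu_s(B/B').
\end{equation}

\section{Abelian groups acting on Fano varieties}\label{fano}

\subsection{}
Boundedness enters only through the following statement. Its first
assertion is obtained as in \cite{PS}. For us the important point is the
uniqueness of the torus.

\begin{proposition}\label{torus}
For every $d\geq1$ there is a constant $a_d\geq1$ with the following
property. Let $F$ be a finitely generated extension of $\CC$, let $X/F$
be a canonical Fano variety of dimension $d$, and let
$B\subseteq\Aut_F(X)$ be a finite abelian group. Then
$\mu_d(B)\leq a_d$. If moreover $\mu_{d-1}(B)>a_d$, then
\begin{enumerate}
\item $X$ is a toric variety under a split torus $T$ containing $B$;
\item for some $l$ with $-lK_X$ very ample, the eigenspaces of $B$ in
$H^0(X,-lK_X)$ are lines and coincide with those of $T$;
\item every torus in $\Aut(X)$ that commutes with $B$ lies in $T$.
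\end{enumerate}
\end{proposition}

\begin{proof}
Canonical Fano varieties of dimension $d$ over $\overline F$ form a
bounded family \cite[Theorem 1.1]{Birkar}. Hence there are $l$ and $e$,
depending only on $d$, such that $|-lK_X|$ embeds $X$ in some $\PP^k$
with degree at most $e$. Then $k<e+d$, and $X$ is cut out as a set by
the space $I$ of forms of degree $e$ that vanish on it.

The group $B$ acts on $H^0(X,-lK_X)$, and there is a basis of
eigenvectors because $F\supseteq\CC$. Let $\Gm^k\subset{\rm PGL}_{k+1}$
be the corresponding diagonal torus, and let $S\supseteq B$ be the
stabilizer of $X$ in it. Since $S$ is the stabilizer of the Pl\"ucker
point of $I$, it is the common kernel of the differences of the weights
that occur in the Pl\"ucker vector. So $S$ belongs to a finite list of
subgroups that depends only on $d$. Let $T$ be its identity component.
We choose $a_d$ to bound the number of components of every $S$ on the
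list, and of the kernel of every nontrivial character of $T$ given by a
ratio of two coordinates.

As $X$ is geometrically irreducible and spans $\PP^k$, the group $S$
acts effectively on it. Thus $\dim T\leq d$. Since
$[B:B\cap T]\leq a_d$, we have $\mu_{\dim T}(B)\leq a_d$, which proves
the first assertion.

Now let $\mu_{d-1}(B)>a_d$. Then $\dim T=d$, so $T$ has a free dense
orbit, which has an $F$-point by Hilbert's Theorem 90. An automorphism
that commutes with $T$ is a translation on this orbit. Hence $S=T$,
which gives (1). Because of the dense orbit, a ratio of two distinct
coordinates defines a nontrivial character of $T$. Its kernel has
dimension $d-1$ and at most $a_d$ components, so it does not contain
$B$. This gives (2). A torus that commutes with $B$ acts on
$H^0(X,-lK_X)$ and preserves the eigenlines of $B$. It therefore lies in
$S=T$.
\end{proof}

\section{Adjoint fibrations}\label{adjoint}

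\subsection{}\label{geography}
Let $W$ be a smooth projective rationally connected $G$-variety of
dimension $n\geq1$. Let $L_0,L_1$ be $G$-invariant $\QQ$-divisors on $W$
that are semiample and big. For $z=(z_0,z_1)\in\RR_{\geq0}^2$ put
$$
L_z=z_0L_0+z_1L_1,\qquad D_z=K_W+L_z.
$$
Since $K_W$ is not pseudo-effective, each ray from the origin contains
exactly one point at which $D_z$ is pseudo-effective but not big. These
points form a curve $\partial$ joining the two axes. Fix an integer $C$
with $z_0+z_1<C$ on $\partial$, and let $\Pi$ be the set of $z$ such
that $z_0+z_1\leq C$ and $D_z$ is pseudo-effective.

On each of the halves $z_0\geq z_1$ and $z_0\leq z_1$ of $\Pi$, the
class of $L_z$ is represented by a klt boundary that depends affinely on
$z$ and contains a fixed ample divisor. So the finiteness of models and
the base point free theorem apply \cite[Corollary 1.1.5, Theorem
3.9.1]{BCHM}. They say that $\Pi$ is a rational polygon, and that it is
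the support of a finite complex of rational convex polygons with the
following property. For each polygon there is a birational contraction
$W\dashrightarrow Y$, with $Y$ normal and projective, which is a weak
log canonical model for all $z$ in that polygon, and on which $D_z$
becomes semiample for rational $z$.

Let $W'$ be any smooth projective variety with birational morphisms to
$W$ and to all the $Y$. We do not require $G$ to act on $W'$ or on $Y$.
We write $L_z$ also for its pullback to $W'$, and $D_z$ also for
$K_{W'}+L_z$. This does not change the section rings. If
$q\colon W'\to Y$ belongs to a polygon and $z$ is a rational point of
that polygon, then
\begin{equation}\label{zariski}
D_z=q^*q_*D_z+E_z,
\end{equation}
where $q_*D_z$ is semiample and $E_z$ is effective and $q$-exceptional.

For rational $z\in\Pi$ let $Z_z=\Proj\bigoplus_lH^0(W,lD_z)$, the sum
being over sufficiently divisible $l$. By \eqref{zariski}, this is the
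contraction of $Y$ defined by $q_*D_z$. It has the following properties.
\begin{enumerate}
\item[(a)] The group $G$ acts on $Z_z$, and $W\dashrightarrow Z_z$ is
equivariant.
\item[(b)] The morphism $\psi\colon W'\to Z_z$ has connected fibers, and
$\psi_*\OO(lD_z)=\OO(l\Theta)$ for an ample $\QQ$-divisor $\Theta$ and
all sufficiently divisible $l$.
\item[(c)] If $z'$ lies in the closure of the open cell containing $z$,
there is a morphism $Z_z\to Z_{z'}$ compatible with the maps from $W'$.
Indeed, the degree of a curve of $Y$ is a nonnegative affine function on
the polygon, so it vanishes at $z'$ if it vanishes at $z$. In
particular, $Z_z$ is constant on open cells.
\end{enumerate}

\begin{definition}
Let $z\in\partial$ be rational. Put $z^+=(1+\varepsilon)z$, where
$\varepsilon>0$ is rational and so small that the segment $(z,z^+]$ lies
in one open cell. The \emph{adjoint fibration} at $z$ is the morphism
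$Z_{z^+}\to Z_z$. We denote the function field of its base by $F_z$ and
its generic fiber by $X_z$.
\end{definition}

Since $D_{z^+}$ is big and $D_z$ is not, $Z_{z^+}$ is birational to $W$
and $\dim X_z>0$. By (b), the field $F_z$ is algebraically closed in
$\CC(W)$.

\begin{proposition}\label{fiber}
The variety $X_z$ is a canonical Fano variety over $F_z$. On the generic
fiber of $W'\to Z_z$, the divisor $D_z$ is $\QQ$-linearly equivalent to
an effective divisor whose components are exactly the prime divisors
with positive discrepancy over $X_z$.
\end{proposition}

\begin{proof}
Put $X=Z_{z^+}$, let $\psi\colon W'\to X$ be the birational morphism,
and put $L_X=\psi_*L_z$. By \eqref{zariski}, the divisor $K_X+L_X$ is
$\QQ$-linearly equivalent to a pullback from $Z_z$, and
$K_X+(1+\varepsilon)L_X$ is ample. Hence $K_X$ and $L_X$ are
$\QQ$-Cartier, and on $X_z$ the divisor $-K_X\sim_\QQ L_X$ is ample.

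Write
$$
K_{W'}=\psi^*K_X+\sum\alpha_iE_i,\qquad L_z=\psi^*L_X-\sum\beta_iE_i,
$$
where the $E_i$ are the exceptional divisors of $\psi$. As $L_z$ is nef,
the negativity lemma gives $\beta_i\geq0$. Formula \eqref{zariski} at
$z^+$ gives $\alpha_i\geq(1+\varepsilon)\beta_i$. Therefore $X$ is
canonical, $\alpha_i-\beta_i\geq0$, and $\alpha_i-\beta_i>0$ exactly
when $\alpha_i>0$. Finally, $D_z\sim_\QQ\sum(\alpha_i-\beta_i)E_i$ on
the generic fiber.
\end{proof}

\begin{corollary}\label{rank}
Put $c_0=1$ and $c_n=\max_{1\leq d\leq n}a_dc_{n-d}$. If $A$ acts
effectively on a rationally connected variety of dimension $n$, then
$\mu_n(A)\leq c_n$.
\end{corollary}

\begin{proof}
Take an adjoint fibration of a smooth projective $A$-model, with fibers
of dimension $d$. Its base is rationally connected. Let $B$ be the
kernel of the action on the base. Apply Propositions \ref{fiber} and
\ref{torus} to $B$, apply induction to $A/B$, and use \eqref{subadd}.
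\end{proof}

\begin{definition}\label{large}
Let $G$ act on the function field $\KK$ of a rationally connected
variety of dimension $n\geq1$. We say that $A$ is \emph{large} on $\KK$
if its image $\overline A$ in $\Aut(\KK)$ satisfies
$\mu_{n-1}(\overline A)>c_n$.
\end{definition}

\section{Toric towers}\label{towers}

\subsection{}
In this section $\KK$ is as in Definition \ref{large}, and $A$ is large
on $\KK$. We replace $G$ by its image in $\Aut(\KK)$.

\begin{definition}
A \emph{step} of $\KK$ is a pair $(F,U)$, where
$\CC\subseteq F\subsetneq\KK$ is a $G$-stable subfield and
$F^*\subset U\subset\KK^*$ is a $G$-stable subgroup, such that
\begin{enumerate}
\item $M=U/F^*$ is a lattice on which $A$ acts trivially;
\item representatives of a basis of $M$ are algebraically independent
over $F$ and generate $\KK$ over $F$.
\end{enumerate}
A \emph{tower} is a chain $\CC=F_0\subset\dots\subset F_r=\KK$ together
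with a step $(F_{i-1},U_i)$ of each $F_i$, $i\geq1$. We put
$M_i=U_i/F_{i-1}^*$.
\end{definition}

Thus $\KK$ is the function field of the $F$-torus $T=\Hom(M,\Gm)$, and
$U$ is its group of monomials. The kernel $B$ of the action of $A$ on
$F$ lies in $T(F)$. If $M$ has rank $d<n$, then \eqref{subadd} gives
$\mu_{n-d-1}(A/B)\geq\mu_{n-1}(A)$. The constants $c_n$ are
nondecreasing, so $A$ is large on $F$.

\begin{definition}
Let $(F,U)$ be a step, and let $M'\subsetneq M$ be a saturated
$G$-stable sublattice with preimage $U'\subset U$. Put $F'=F(U')$. Then
$(F',F'^*U)$ is a step of $\KK$ with lattice $M/M'$, called a
\emph{quotient} of $(F,U)$. If $M'\neq0$, then $(F,U')$ is a step of
$F'$. Replacing a step of a tower by two steps in this way is called
\emph{splitting}, and the inverse operation is called \emph{merging}.
\end{definition}

A splitting forgets how the new monomials were normalized over $F'$. So
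two adjacent steps can often be merged in many ways, and this is the
source of maps that are not monomial.

\begin{proposition}\label{adjointstep}
In the setting of \ref{geography}, let $\CC(W)=\KK$ and let
$z\in\partial$ be rational. Let $B_z$ be the kernel of the action of $A$
on $F_z$. Then conclusions (1)--(3) of Proposition \ref{torus} hold for
$X_z$ and $B_z$. If $U_z$ is the group of monomials for the resulting
torus $T_z$, then $(F_z,U_z)$ is a step of $\KK$.
\end{proposition}

\begin{proof}
Let $d=\dim X_z$. By \eqref{subadd} and Corollary \ref{rank},
$$
a_dc_{n-d}\leq c_n<\mu_{n-1}(A)\leq\mu_{d-1}(B_z)\,c_{n-d}.
$$
So Proposition \ref{torus} applies. By its part (2), the group $U_z$ is
generated by the ratios of eigenvectors of $B_z$ in
$H^0(X_z,-lK_{X_z})$. The group $G$ acts semilinearly on this space and
normalizes $B_z$, so it permutes the eigenlines and preserves $U_z$. The
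group $A$ commutes with $B_z$, so it preserves each eigenline and acts
trivially on $U_z/F_z^*$.
\end{proof}

The next proposition compares these steps with a given one.

\begin{proposition}\label{compare}
Let $(F,U)$ be a step with torus $T$, and let $z\in\partial$ be
rational. Suppose that $F\subseteq F_z$, and that this inclusion is
induced by a morphism from $Z_z$ to a model $S$ of $F$. Denote generic
fibers over $S$ by the subscript $F$. Suppose also that $W'_F$ has a
birational morphism $r$ to a $\QQ$-factorial projective toric variety
$V/F$ with monomials $U$, such that
\begin{equation}\label{positive}
D_w-r^*r_*D_w\geq0\quad\text{on $W'_F$, for $w=z$ and $w=z^+$.}
\end{equation}
Then $(F_z,U_z)$ is a quotient of $(F,U)$.
\end{proposition}

\begin{proof}
By \ref{geography}(b) and \eqref{positive}, for both values of $w$ we
have
$$
(Z_w)_F=\Proj\bigoplus_lH^0(W'_F,lD_w)=\Proj\bigoplus_lH^0(V,l\,r_*D_w).
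$$
Every divisor on $V$ is linearly equivalent to a $T$-invariant one.
Hence $T$ acts on $(Z_{z^+})_F$ and on $(Z_z)_F$, the morphism between
them is equivariant, and $F_z$ is generated over $F$ by $U'=U\cap F_z$.
The lattice $M'=U'/F^*$ is $G$-stable. It is saturated because $F_z$ is
algebraically closed in $\KK$.

The subtorus $T'=\Hom(M/M',\Gm)$ acts trivially on $(Z_z)_F$. After base
change to $F_z$ it therefore acts on $X_z$, with a dense orbit. It
commutes with $B_z$, since $B_z\subset T(F)$. By Proposition
\ref{torus}(3) it equals $T_z$. Thus $U_z=F_z^*U$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $G$ act on the function field $\KK$ of a rationally connected
variety, and suppose that the normal abelian subgroup $A$ is large on
$\KK$. Then $\KK$ has a tower, and any two towers of $\KK$ are connected
by a finite sequence of splittings and mergings.
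\end{theorem}

\begin{proof}
We use induction on the dimension. Steps exist by Proposition
\ref{adjointstep}. If $(F,U)$ is a step, then either $F=\CC$ or $A$ is
large on $F$, which is again rationally connected. So every step is the
last step of a tower, and any two towers with the same last step are
connected. A tower ending in $(F,U)$ can be split so as to end in any
given proper quotient of $(F,U)$. It therefore suffices to show that any
two steps of $\KK$ are equivalent, for the equivalence relation
generated by taking quotients.

First we show that every step $(F,U)$ has a quotient that comes from an
adjoint fibration. Choose a $G$-invariant smooth projective fan in the
lattice dual to $M$; one exists by equivariant resolution. It defines a
smooth projective toric variety $V/F$ with monomials $U$, on which $G$
acts semilinearly. Spreading out and resolving equivariantly, we get a
morphism $f\colon W\to S$ of smooth projective $G$-varieties with
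generic fiber $V$. Choose invariant ample divisors $L$ on $W$ and $L_S$
on $S$. Let $\tau$ be the positive rational number for which
$K_V+\tau L|_V$ is on the boundary of the effective cone of $V$. The
algebra $\bigoplus_lf_*\OO(l(K_W+\tau L))$ is finitely generated
\cite[Theorem 1.2]{BCHM}. Put
$$
L_0=\tau L+kf^*L_S,\qquad k\gg0.
$$
Then $K_W+L_0$ is $\QQ$-effective but not big, and the $\Proj$ of its
section ring is the relative $\Proj$ of this algebra. So $z=(1,0)$ lies
on $\partial$, whatever $L_1$ is, and $Z_z$ has a morphism to $S$. For
$w$ on the ray through $z$, the divisor in \eqref{positive} is the
relative canonical divisor of $W'_F\to V$, which is effective. By
Proposition \ref{compare}, the step $(F_z,U_z)$ is a quotient of
$(F,U)$. It is determined by the section rings of the divisors
$K_W+sL_0$, so it is unchanged if we pull $L_0$ back to a higher smooth
$G$-model.

Given two steps, we apply this construction to both and pass to a common
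smooth $G$-model $W$. We obtain divisors $L_0,L_1$ as in
\ref{geography}, such that the steps at the two ends of $\partial$ are
quotients of the given ones. The curve $\partial$ is a chain of edges of
our complex. By \ref{geography}(c) the adjoint fibration, and hence the
step $(F_z,U_z)$, is constant on each open edge, because $z^+$ lies in
the unique adjacent open polygon. It remains to show that the step of an
open edge is a quotient of the step at either endpoint $y$.

Let $(F,U)=(F_y,U_y)$ and $S=Z_y$. The variety $X_y$ is toric and
canonical, so it has a projective crepant toric model $V$ that is
$\QQ$-factorial and terminal. Enlarge $W'$ so that there is a morphism
$r\colon W'_F\to V$. The exceptional divisors of $r$ are exactly those
with positive discrepancy over $X_y$. By Proposition \ref{fiber}, each
of them has a strictly positive coefficient in $D_y-r^*r_*D_y$. The
coefficients of $D_w-r^*r_*D_w$ are continuous in $w$. Hence
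\eqref{positive} holds when $z$ is a rational point of the open edge
close to $y$ and $\varepsilon$ is small. There is a morphism
$Z_z\to Z_y$ by \ref{geography}(c), so Proposition \ref{compare}
applies.
\end{proof}

\section{The normalizer of a diagonal group}\label{normalizer}

\subsection{}
Let $A=(\ZZ/m)^n$ act diagonally on $\KK=\CC(x_1,\dots,x_n)$. Its
normalizer in the Cremona group $\Aut_\CC(\KK)$ contains the monomial
maps ${\rm GL}_n(\ZZ)$. It also contains the \emph{mutations}
$$
(x_1,\dots,x_n)\longmapsto
\bigl(x_1,\dots,x_{n-1},\,x_nf(x_1^m,\dots,x_{n-1}^m)\bigr),
$$
where $f$ is any nonzero rational function.

\begin{theorem}\label{noether}
If $m>c_n$, the normalizer of $A$ in the Cremona group is generated by
monomial maps and mutations.
\end{theorem}

\begin{proof}
Call $(y_1,\dots,y_n)$ a \emph{frame} if the $y_j$ generate $\KK$ and
are eigenvectors of $A$. Their characters then form a basis of
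$\widehat A$ over $\ZZ/m$. Hence the frames are exactly the images of
$(x_1,\dots,x_n)$ under the normalizer. Call two frames equivalent if
they are related by a sequence of monomial substitutions and mutations.
We must show that all frames are equivalent.

Take $G=A$ and consider a tower. Every class in $M_i$ is represented by
an eigenvector. Indeed, for $u\in U_i$ the line $F_{i-1}u$ is
$A$-stable, and the kernel of the action of $A$ on $F_{i-1}$ acts on it
by a character. Extend this character to $A$, twist the action by its
inverse, and apply Hilbert's Theorem 90. Choosing eigenvectors that
represent bases of $M_1,\dots,M_r$, we obtain a frame adapted to the
tower.

Let $y$ be an adapted frame, and write $F_{i-1}=\CC(y_1,\dots,y_k)$.
Every eigenvector in $F_{i-1}$ is a monomial in $y_1,\dots,y_k$ times a
function of $y_1^m,\dots,y_k^m$. So any other adapted frame is obtained
from $y$ by monomial substitutions and mutations, changing one step at a
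time from the top down. Thus each tower determines an equivalence class
of frames.

A splitting does not change this class, since a basis of $M_i$ that
extends a basis of $M'$ gives a frame adapted to both towers. Every
frame is adapted to the one-step tower formed by its monomials. Now
apply Theorem \ref{main}.
\end{proof}

\section{The lattices of birational tori}\label{lattices}

\subsection{}
A \emph{$G$-torus} is a variety $X\cong\Gm^n$ with an effective action
of $G$ in which $A$ acts by translations. Put $H=G/A$ and
$\Lambda=\ZZ[1/|H|]$. The lattice $M=\CC[X]^*/\CC^*$ and its dual $N$
are $H$-modules, and the weights of monomials define an equivariant
surjection $\rho\colon M\to\widehat A$. A $G$-torus is the same thing as
a one-step tower.

Suppose that $\mu_{n-1}(A)>1$, and let $V$ be a faithful $n$-dimensional
representation of $G$. Its $n$ weights generate $\widehat A$, so they
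are distinct, and $G$ permutes the weight lines. Hence $V$ contains an
open $G$-torus whose lattice is a permutation module.

\begin{corollary}\label{irreducible}
If $A$ is large and $M\otimes\QQ$ is irreducible, then every
$G$-birational map from $X$ to a $G$-torus is an isomorphism.
\end{corollary}

\begin{proof}
The tower of $X$ admits no splitting and no merging, so by Theorem
\ref{main} it is the only tower.
\end{proof}

For a reducible lattice there can be infinitely many towers, but the
following invariant survives.

\begin{theorem}\label{isogeny}
Let $X$ and $X'$ be $G$-birational $G$-tori on which $A$ is large. Then
there is an isomorphism of $H$-modules
$g\colon M\otimes\Lambda\to M'\otimes\Lambda$ such that
\begin{enumerate}
\item $\rho'g=\rho$ as maps to $\widehat A\otimes\Lambda$;
\item for every subgroup $\Gamma\subseteq H$, the transpose map
$N'^{\,\Gamma}\otimes\QQ\to N^\Gamma\otimes\QQ$ has determinant $\pm1$
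with respect to the lattices $N'^{\,\Gamma}$ and $N^\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Identify the two function fields with $\KK$, and let $\TT$ be any tower
of $\KK$. Let $Q_i\subseteq\widehat A$ be the character group of the
image of $A$ in $\Aut(F_i)$. The action on $U_i$ of the elements of $A$
that fix $F_{i-1}$ defines an equivariant surjection
$M_i\to Q_i/Q_{i-1}$. Put
$$
P(\TT)=\bigoplus_iM_i\otimes\Lambda.
$$
Each summand is a projective $\Lambda[H]$-module, so these surjections
lift to equivariant maps $M_i\otimes\Lambda\to Q_i\otimes\Lambda$. We
call the sum $P(\TT)\to\widehat A\otimes\Lambda$ of such lifts a
\emph{marking}. A marking maps the sum of the first $i$ summands onto
$Q_i\otimes\Lambda$. By projectivity again, any two markings differ by a
block unitriangular automorphism of the $H$-module $P(\TT)$.

Suppose that $\TT_1$ is obtained from $\TT$ by splitting $M_i$ along a
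sublattice. An equivariant complement to this sublattice over $\Lambda$
gives an isomorphism $P(\TT_1)\to P(\TT)$, and a marking of $\TT$ pulls
back to a marking of $\TT_1$. By Theorem \ref{main}, the towers of $X$
and $X'$ are connected by a chain of splittings and mergings. Their only
markings are $\rho$ and $\rho'$. Composing the above isomorphisms, their
inverses, and unitriangular automorphisms along the chain, we obtain an
isomorphism $g$ that satisfies (1).

To prove (2), let $\widetilde\Gamma\subseteq G$ be the preimage of
$\Gamma$. Let $\Sigma$ be the set of $\widetilde\Gamma$-invariant
valuations $v\colon\KK^*\to\RR$, trivial on $\CC^*$, that are monomial
at every step of $\TT$. This means that $v(\sum u_j)=\min v(u_j)$
whenever the $u_j\in U_i$ have distinct classes in $M_i$. The set
$\Sigma$ is unchanged by splitting, so it is the same for all towers.

A \emph{chart} of $\TT$ is a list $u_1,\dots,u_k$ of
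$\widetilde\Gamma$-invariant elements of the groups $U_i$ whose classes
form a basis of $P(\TT)^\Gamma\otimes\QQ$. Charts exist, as one sees by
taking products over $\widetilde\Gamma$. The monomial extensions to
$F_i$ of an invariant valuation of $F_{i-1}$ form an affine space under
$\Hom(M_i,\RR)$, and the invariant ones form an affine space under
$\Hom(M_i,\RR)^\Gamma$. Hence the functions $v\mapsto v(u_j)$ identify
$\Sigma$ with $\RR^k$. For $u\in U_i$, the number
$|\widetilde\Gamma|\,v(u)$ is the value of $v$ on the product of the
conjugates of $u$. It follows by induction on $i$ that for every
$f\in\KK^*$ the function $v\mapsto v(f)$ is homogeneous and piecewise
linear in these coordinates.

To the element $[u_1]\wedge\dots\wedge[u_k]$ of
$\bigwedge^k(P(\TT)^\Gamma\otimes\QQ)$ we assign the piecewise constant
volume form $dv(u_1)\wedge\dots\wedge dv(u_k)$ on $\Sigma$, and we
extend linearly. This assignment does not depend on the chart. Indeed,
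the Jacobian matrix between two charts is block triangular, and its
diagonal blocks are the changes of basis in the spaces
$M_i^\Gamma\otimes\QQ$. The assignment is preserved by unitriangular
automorphisms. It is also compatible with the isomorphism attached to a
splitting, because one list can serve as a chart for both towers.
Therefore $\omega$ and $g(\omega)$ define the same form on $\Sigma$, for
every $\omega\in\bigwedge^k(M^\Gamma\otimes\QQ)$.

At the two ends of the chain we have
$N^\Gamma\otimes\RR=\Sigma=N'^{\,\Gamma}\otimes\RR$. This piecewise
linear bijection takes $N^\Gamma$ onto $N'^{\,\Gamma}$, since both are
the set of $\ZZ$-valued valuations in $\Sigma$. On each full-dimensional
cone of linearity it is therefore given by an isomorphism of these
lattices. So the covolume of $N^\Gamma$ for $\omega$ equals the covolume
of $N'^{\,\Gamma}$ for $g(\omega)$, which is (2).
\end{proof}

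\section{Ray class groups}\label{ray}

\subsection{}
Let $R$ be the ring of integers of a number field, and let $Q$ be a
finite $R$-module generated by $k$ elements. Then
$\bigwedge^kQ\cong R/\mathfrak m$ for an ideal $\mathfrak m$. Consider
pairs consisting of an invertible $R$-module $J$ and a surjection
$J\to\bigwedge^kQ$. For $k\geq1$, their isomorphism classes form a
torsor under the ray class group $\Cl_{\mathfrak m}(R)$, with no
condition at the infinite places. A surjection $P\to Q$ from a
projective module of rank $k$ gives such a pair
$\bigwedge^kP\to\bigwedge^kQ$, whose class we call its
\emph{determinant}. For $k=0$ we take the group and the determinant to
be trivial. The case $R=\ZZ$ of the next statement is in \cite{RY2}.

\begin{proposition}\label{dedekind}
The determinant is a bijection from the isomorphism classes of
surjections $P\to Q$, with $P$ projective of rank $k$, to this torsor.
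\end{proposition}

\begin{proof}
Let $\mathfrak a$ be the annihilator of $Q$. By Steinitz's theorem we
may write $P=R^{k-1}\oplus J$, where $J\cong\bigwedge^kP$ is an ideal
prime to $\mathfrak a$. Every $J$ occurs. Composing a surjection with
automorphisms of $P/\mathfrak aP$ multiplies the map
$J\to\bigwedge^kQ$ by arbitrary units of $R/\mathfrak m$. So every
determinant occurs.

Suppose that two surjections have the same determinant. We may assume
that they have the same source $P$ and induce the same map on
$\bigwedge^kP$. The group ${\rm SL}_k(R/\mathfrak a)$ is generated by
elementary matrices, and these lift to automorphisms of $P$. It is
therefore enough to relate the two surjections by an element of
${\rm SL}_k(R_0)$ for each local factor $R_0$ of $R/\mathfrak a$. Write
the corresponding factor of $Q$ as
$\bigoplus_{i=1}^kR_0/\mathfrak a_i$, where
$\mathfrak a_1\subseteq\dots\subseteq\mathfrak a_k\subseteq R_0$. By
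Nakayama's lemma, each of the two surjections is the standard one in
some basis of $R_0^k$. The change of basis has determinant congruent to
$1$ modulo $\mathfrak a_k$. We can make it equal to $1$ by rescaling the
last basis vector, and this does not change the image of that vector in
$Q$.
\end{proof}

\subsection{}
Now let $G=A\rtimes\langle\sigma\rangle$, where $\sigma$ has prime order
$p\nmid|A|$ and acts nontrivially on $A$. Put $\OO=\ZZ[\zeta_p]$. Then
$\widehat A=Q_1\oplus Q_\zeta$, where $\sigma$ fixes $Q_1$ and $Q_\zeta$
is an $\OO$-module on which $\sigma$ acts as $\zeta_p$. Dually,
$$
G=A_1\times G_\zeta,\qquad G_\zeta=A_\zeta\rtimes\langle\sigma\rangle.
$$

For a $G$-torus $X$ of dimension $n$, let $M_\zeta\subseteq M$ be the
kernel of $1+\sigma+\dots+\sigma^{p-1}$. It is a projective $\OO$-module
of some rank $a\geq1$. The quotient $M/M_\zeta$ is a lattice of some
rank $k$ with trivial action. The map $\rho$ induces surjections
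\begin{equation}\label{twomaps}
M/M_\zeta\longrightarrow Q_1,\qquad M_\zeta\longrightarrow Q_\zeta.
\end{equation}
We denote their determinants by $\delta_1(X)$ and $\delta_\zeta(X)$.

Assume that $\mu_{n-1}(A)>c_n$. Then $\widehat A/\ell\widehat A$ has
dimension $n$ for some prime $\ell$, and so it is isomorphic to
$M/\ell M$. Thus $a$ and $k$ depend only on $G$. Let
$\mathfrak m_1\subseteq\ZZ$ and $\mathfrak m_\zeta\subseteq\OO$ be the
annihilators of $\bigwedge^k_\ZZ Q_1$ and $\bigwedge^a_\OO Q_\zeta$.

\begin{theorem}\label{classification}
In the above setting, two $n$-dimensional $G$-tori, and in particular
two faithful $n$-dimensional representations of $G$, are $G$-birational
if and only if they have the same determinants $\delta_1$ and
$\delta_\zeta$. The birational classes of $G$-tori form a torsor under
$$
\Cl_{\mathfrak m_1}(\ZZ)\times\Cl_{\mathfrak m_\zeta}(\OO).
$$
A class contains a representation if and only if $k\geq a$ and $M_\zeta$
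is free over $\OO$.
\end{theorem}

\begin{proof}
Suppose that $X$ and $X'$ are birational, and take $g$ from Theorem
\ref{isogeny}. Here $\Lambda=\ZZ[1/p]$ and
$\widehat A\otimes\Lambda=\widehat A$. The lattice $N^H$ is dual to
$M/M_\zeta$. So condition (2) for $\Gamma=H$ says that $g$ identifies
$\bigwedge^k(M/M_\zeta)$ with $\bigwedge^k(M'/M'_\zeta)$, and (1) gives
$\delta_1(X)=\delta_1(X')$. Condition (2) for $\Gamma=1$ then shows that
the restriction of $g$ to $M_\zeta\otimes\QQ$ has determinant $\pm1$
with respect to the $\ZZ$-lattices $M_\zeta$ and $M'_\zeta$. The only
prime of $\OO$ over $p$ is $\mathfrak p=(1-\zeta_p)$. Hence $g$ maps
$\bigwedge^a_\OO M_\zeta$ onto $\mathfrak p^j\bigwedge^a_\OO M'_\zeta$
for some $j\in\ZZ$, and the determinant just mentioned is $\pm p^j$.
Thus $j=0$ and $\delta_\zeta(X)=\delta_\zeta(X')$.

For the converse, let $F\subseteq\CC(X)$ be generated by the monomials
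with classes in $M_\zeta$. It is the function field of a torus on which
the endomorphism $1-\sigma$ is surjective. So the action of $\sigma$ on
this torus has a fixed point, which we take as the origin. The action of
$G$ on $F$ is then determined by $M_\zeta\to Q_\zeta$. The group $A_1$
acts trivially on $F$, and $G_\zeta$ acts effectively.

Monomials representing a basis of $M/M_\zeta$ span $G$-stable lines over
$F$. By Hilbert's Theorem 90, these lines are spanned by
$G_\zeta$-invariant elements $t_1,\dots,t_k$. We have
$\CC(X)=F(t_1,\dots,t_k)$, and $A_1$ acts on the $t_j$ through
$M/M_\zeta\to Q_1$. So $X$ is birational to the product of the two tori
defined by \eqref{twomaps}. By Proposition \ref{dedekind}, this product
is determined by $\delta_1(X)$ and $\delta_\zeta(X)$, and all pairs of
determinants occur.

The lattice of a representation is
$\ZZ[H]^a\oplus\ZZ^{k-a}$, so $k\geq a$ and $M_\zeta$ is free. Freeness
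can be read off from $\delta_\zeta$. Conversely, suppose that these two
conditions hold. As $p$ is invertible on $\widehat A$, any two
surjections \eqref{twomaps} are induced by an equivariant surjection
$\ZZ[H]^a\oplus\ZZ^{k-a}\to\widehat A$. This surjection defines the
required representation.
\end{proof}

\begin{question}
Do Theorems \ref{noether} and \ref{isogeny} remain true when $A$ is only
assumed to contain $(\ZZ/m)^n$ for some $m\geq2$?
\end{question}

Our method cannot decide this, because for small $m$ an adjoint fibration
may have fibers that are not toric.

\section{Examples}

\begin{example}\label{wreath}
Let $G=(\ZZ/m)\wr(\ZZ/p)$, where $p\nmid m$ and $m>c_p$. Then
$\widehat A=(\ZZ/m)[\sigma]/(\sigma^p-1)$. The faithful $p$-dimensional
representations of $G$ are the representations $V_u$ induced from the
units $u$ of this ring. By Theorem \ref{classification}, $V_u$ and
$V_{u'}$ are birational if and only if
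$$
u'(1)\equiv\pm u(1)\quad\text{and}\quad
u'(\zeta_p)\equiv\eta\,u(\zeta_p)\pmod m
$$
for some unit $\eta$ of $\ZZ[\zeta_p]$. If $p$ is odd and $m$ is a prime
congruent to $1$ modulo $p$, then Dirichlet's unit theorem shows that
there are at least $(m-1)^{(p+3)/2}/4p$ classes.

Restriction to abelian subgroups separates these representations into
only $(m-1)/2$ families. Indeed, by \cite{RY2} the birational class of
the restriction to $A$ is given by
$\pm u(1)\,{\rm Norm}(u(\zeta_p))$. An abelian subgroup not contained in
$A$ is cyclic, and all its faithful $p$-dimensional representations are
birational.
\end{example}

Finally, Theorem \ref{main} does need a lower bound on the size of $A$.

\begin{example}
The group $A=(\ZZ/4)^4$ acts effectively on the Fermat quartic
threefold, and $\mu_2(A)=16$. This threefold is rationally connected but
not rational \cite{IM}, so its function field has no tower.
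\end{example}

\end{document}
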